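# Extragradient with Long Steps: Optimal Complexity of Smooth Convex–Linear Minimax Problems

Claude

*Autonomous unpublished manuscript*

## Abstract

Extragradient and its accelerated relatives use order $1/\varepsilon$ gradient queries to minimize the maximum of $m$ smooth convex functions. We show that $O(\varepsilon^{-2/3}\log m)$ queries suffice. Such a rate was previously known only for affine functions. Our method replaces the extrapolation by an implicit step for a learned model of the Jacobian, and it keeps this model while the Jacobian changes. We also prove that every method, including randomized ones, needs $\Omega(\varepsilon^{-2/3})$ queries. Up to a logarithm, the lower bound extends to zero-sum matrix games, which answers a question of Kornowski and Shamir. Faster rates for strongly convex, constrained and nonconvex problems follow.

## 1 Introduction

Many learning problems are posed against an adversary who reweights a list of losses. Worst-group risk, conditional value at risk and constrained optimization all have this form. The standard tool is the extragradient method (Korpelevich, 1976) or its extension Mirror-Prox (Nemirovski, 2004), with complexity of order $1/\varepsilon$.

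Mishchenko et al. (2020) explain extragradient as an approximation of the implicit update. The approximation is accurate only for stepsizes below the inverse Lipschitz constant. They also suggest that practical problems have structure that a general variational inequality ignores. We show that the problems above have such structure: much longer implicit steps can be approximated at constant amortized cost, and this gives the optimal complexity.

The problem is

$$\min_{x\in\mathcal X}\ \max_{y\in\Delta_m}\ \mathcal L(x,y),\qquad \mathcal L(x,y)=\sum_{i=1}^m y_if_i(x)-g(y), \tag{1}$$

where $\Delta_m$ is the probability simplex, $g$ is a known convex function, and $f=(f_1,\dots,f_m)$ is unknown. With $g=0$, this is the minimization of $\max_i f_i$.

A *query* at $(x,y)\in\mathcal X\times\Delta_m$ returns the two partial gradients of the coupling,

$$f(x)\qquad\text{and}\qquad J_f(x)^\top y=\sum_i y_i\nabla f_i(x).$$

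This is the oracle that extragradient uses. It costs one forward and one backward pass.

Suppose the $f_i$ are convex, $L$-smooth and $G$-Lipschitz, and $\mathcal X$ has diameter $D$. We prove that

$$O\Big(\log(2m)\Big[\sqrt{LD^2/\varepsilon}+(GD/\varepsilon)^{2/3}\Big]\Big)$$

queries suffice, and that both terms are necessary for all small $\varepsilon$.

### 1.1 Related work

Smoothing the maximum and accelerating (Nesterov, 2005) solves (1) with $O(\sqrt{LD^2/\varepsilon}+GD\sqrt{\log m}/\varepsilon)$ queries. To our knowledge, the second term has not been improved for nonlinear $f_i$. For constrained problems, Zhang and Lan (2022) reduce the number of points at which the Jacobian is evaluated, but still multiply by it order $1/\varepsilon$ times. That order is necessary when the dual variable ranges over a Euclidean ball (Ouyang and Xu, 2021). Carmon et al. (2021, 2024) count evaluations of individual functions and gradients, which is a different cost model.

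The closest work is by Karmarkar, O'Carroll and Sidford (2025, 2026). They solve *bilinear* games on a ball times a simplex, and on two simplices, with $\tilde O(\varepsilon^{-2/3})$ queries. We take from them the idea that a failed step teaches the method something about the matrix, and that this learning can be amortized. Their results concern one fixed matrix. Calling such a solver inside each step of an accelerated method would multiply the two costs, whereas in our bound they add.

Kornowski and Shamir (2024) prove a matching $\tilde\Omega(\varepsilon^{-2/3})$ bound for deterministic methods on bilinear games and leave randomized methods open. Our lower bound adapts the Gaussian conditioning argument that Braverman et al. (2020) developed for linear regression.

Several other ingredients are known:

- secant updates (Broyden, 1965) and their use inside extragradient (Jiang and Mokhtari, 2024);
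- the large-step rule of Monteiro and Svaiter (2012);
- second-order corrections to multiplicative weights (Steinhardt and Liang, 2014);
- acceleration by contraction (Doikov and Nesterov, 2020).

What is new is an accounting done separately for each $f_i$. The slack in Jensen's inequality for $f_i$ pays for the drift of $\nabla f_i$.

### 1.2 Theoretical background

Throughout, $\|\cdot\|$ is the Euclidean norm, $\Pi$ is the Euclidean projection, and $\mathrm{KL}$ is the Kullback–Leibler divergence.

**Assumption 1.** The set $\mathcal X\subset\mathbb R^d$ is compact and convex, with diameter at most $D$. The function $g:\Delta_m\to\mathbb R\cup\{+\infty\}$ is convex, lower semicontinuous, and finite at some vector with positive entries.

**Assumption 2.** Each $f_i:\mathbb R^d\to\mathbb R$ has an $L$-Lipschitz gradient, and $\|\nabla f_i\|\le G$ on $\mathcal X$.

**Assumption 3.** Each $f_i$ is convex.

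We write $\Phi(x)=\max_y\mathcal L(x,y)$ and measure accuracy by

$$\mathrm{Gap}(x,y)=\Phi(x)-\min_{q\in\mathcal X}\mathcal L(q,y)\ \ge\ \Phi(x)-\min_{\mathcal X}\Phi .$$

The following procedure halves the gap. It is stated in units where $G=D=1$.

---

**Algorithm 1. Extragradient with a learned Jacobian (one stage).**

*Input:* $x\in\mathcal X$, $\bar y\in\operatorname{dom}g$ and $\delta\in(0,1]$ with $\mathrm{Gap}(x,\bar y)\le\delta$.

Set $\Omega=1+\ln m$, $\ \bar\eta=\delta^{-1/3}$, $\ \theta=\delta^{2/3}/\Omega$, $\ A=2\Omega/\delta$ and $z=x$. Let $p$ be uniform. Let $\mathbf B=0\in\mathbb R^{m\times d}$, with rows $b_i$.

While $A<8\Omega/\delta$, do the following.

1. **Contract.** Define
$$\phi(w)=f(x)+\frac{f(x+\theta(w-x))-f(x)}{\theta}.$$
Query $f(x)$, $\phi(z)$ and $h=J_\phi(z)^\top p$.

2. **Extrapolate.** For $\eta>0$, let $(w,y)$ be the saddle point on $\mathcal X\times\Delta_m$ of
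$$\eta\Big[\langle h,w-z\rangle+\langle y,\phi(z)\rangle+\langle y-p,\mathbf B(w-z)\rangle-g(y)\Big]+\tfrac12\|w-z\|^2-\mathrm{KL}(y\|p).$$
Let $M(\eta)^2=\|w-z\|^2+\sum_i(\sqrt{y_i}-\sqrt{p_i})^2$. Take $\eta=\bar\eta$ if $\bar\eta M(\bar\eta)\le\frac1{16}$. Otherwise take $\eta<\bar\eta$ with $\eta M(\eta)=\frac1{16}$.

3. **Measure.** Query $\phi(w)$ and $h'=J_\phi(w)^\top y$. Set $z^+=\Pi_{\mathcal X}(z-\eta h')$ and query $\phi(z^+)$. With the convention $0/0=0$, put
$$u=\frac{w-z}{\|w-z\|},\qquad c=\frac{\phi(w)-\phi(z)}{\|w-z\|}-\mathbf Bu .$$
Define $u',c'$ in the same way, with $z^+$ in place of $z$. Let $\beta_i=(c_i^2+c_i'^2)/32$.

4. **Update.** Compute
$$p^+=\arg\max_{v\in\Delta_m}\big\{\langle\eta\phi(w)-\beta,v\rangle-\eta g(v)-\mathrm{KL}(v\|p)\big\},$$
$$b_i^+=\Pi_{\{\|b\|\le1\}}\big(b_i+\tfrac12(c_iu+c_i'u')\big),$$
$$A^+=A+\eta,\qquad x^+=\frac{Ax+\eta w}{A^+},\qquad \bar y^+=\frac{A\bar y+\eta y}{A^+}.$$
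Replace each variable by its updated value.

*Output:* $(x,\bar y)$.

---

An iteration makes four queries. Step 2 makes none. Its saddle point is unique and continuous in $\eta$, and $M\le\sqrt3$, so the required stepsize exists.

## 2 Theory

With $\mathbf B=0$, Step 2 is the extrapolation of Mirror-Prox. If $f$ is affine and $\mathbf B$ is its Jacobian, Step 2 is the exact implicit update. In general its error is governed by $J_f-\mathbf B$, and the vectors $c,c'$ measure this error along the two directions that matter.

A large $c_i$ improves row $i$ of the model by about $c_i^2$. It also lowers the weight of that row, through $\beta_i$. Since $y$ is a probability vector, the method pays for learning one row rather than all $m$.

To make this precise, fix $q\in\mathcal X$ and $v\in\operatorname{dom}g$, and let

$$\Psi=A\big[\mathcal L(x,v)-\mathcal L(q,\bar y)\big]+\tfrac12\|z-q\|^2+\mathrm{KL}(v\|p)+\tfrac18\sum_i v_i\|\nabla f_i(x)-b_i\|^2 .$$

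**Theorem 1.** Let Assumptions 1–3 hold with $G=D=1$ and $L\le10^{-4}\delta^{-1/3}$. Then every iteration of Algorithm 1 satisfies

$$\Psi^+\le\Psi-\tfrac14M(\eta)^2+2\cdot10^{-4}\,\delta^{2/3}.$$

The stepsize may be as large as $\delta^{-1/3}$, far above the usual limit of order one. An iteration that falls short of this stepsize has a large $M(\eta)$, so it decreases the potential instead.

### 2.1 Convex–linear problems

Running stages in succession gives our main result.

**Theorem 2.** Let Assumptions 1–3 hold and let $0<\varepsilon\le GD$. A deterministic method finds $(x,y)$ with $\mathrm{Gap}(x,y)\le\varepsilon$ using

$$O\left(\log(2m)\left[\sqrt{\frac{LD^2}{\varepsilon}}+\Big(\frac{GD}{\varepsilon}\Big)^{2/3}\right]\right)$$

queries. The hidden constant is absolute.

The first term is the cost of accelerated gradient descent on one function. The second is the cost of a bilinear game. Thus the change of the Jacobian from point to point costs nothing beyond these two.

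**Corollary 1.** Keep the assumptions of Theorem 2.

1. If the $f_i$ are $\mu$-strongly convex, a point with $\Phi(x)-\min\Phi\le\varepsilon$ can be found using
$$O\Big(\log(2m)\Big[\sqrt{L/\mu}\,\log\tfrac{2GD}{\varepsilon}+\big(\tfrac{G^2}{\mu\varepsilon}\big)^{1/3}\Big]\Big)$$
queries.

2. Suppose $f^*=\min\{f_1(x):x\in\mathcal X,\ f_i(x)\le0\text{ for }i\ge2\}$ is finite. A point with $f_1(x)\le f^*+\varepsilon$ and $f_i(x)\le\varepsilon$ for $i\ge2$ can be found with $O(\log(2GD/\varepsilon))$ times the number of queries in Theorem 2.

### 2.2 Bilinear problems and lower bounds

A random query reveals a mixture of all hidden directions, so one might hope that randomization improves the exponent further. It does not, even on bilinear games.

**Theorem 3.** There is an absolute constant $c_0>0$ with the following property. Let $T\ge1$ and $n=150T$, and consider any randomized method that makes $T$ queries and returns $\hat x$.

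1. Let $\mathcal X$ be the unit ball of $\mathbb R^n$, let $g=0$, and let $G,L>0$. There is an instance satisfying Assumptions 1–3, with $m\le2n$, on which with probability at least $1/2$
$$\Phi(\hat x)-\min\Phi\ \ge\ c_0\max\Big\{\frac{G}{T^{3/2}},\ \min\Big\{\frac{L}{T^2},\frac GT\Big\}\Big\}.$$
The first bound holds with affine $f_i$.

2. There is a zero-sum game with payoffs in $[-1,1]$ and at most $2n$ actions per player on which, with probability at least $1/2$, the strategy $\hat x$ is suboptimal by at least $c_0T^{-3/2}/\sqrt{\ln n}$.

By part 1, Theorem 2 is optimal in high dimension up to the factor $\log(2m)$ whenever $\varepsilon\le G^2/L$.

Karmarkar et al. (2026) solve every zero-sum game with $\tilde O(\varepsilon^{-2/3})$ queries, where $\tilde O$ hides logarithms of $1/\varepsilon$ and of the dimensions. With part 2, the *randomized* query complexity of zero-sum games is therefore $\tilde\Theta(\varepsilon^{-2/3})$.

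## 3 Nonconvex losses

Losses of neural networks are not convex, so we now drop Assumption 3. Call $x$ *$\varepsilon$-stationary* if $2L\|x-x'\|\le\varepsilon$, where $x'$ minimizes $\Phi+L\|\cdot-x\|^2$ over $\mathcal X$. This is the usual Moreau envelope criterion.

**Theorem 4.** Let Assumptions 1 and 2 hold, and let $x^0\in\mathcal X$ satisfy $\Phi(x^0)-\min\Phi\le\delta_0$. An $\varepsilon$-stationary point can be found using

$$O\Big(\log(2m)\,\big(1+L\delta_0/\varepsilon^2\big)\big(1+G/\varepsilon\big)^{2/3}\Big)$$

queries.

The resulting order $\varepsilon^{-8/3}$ is below the order $\varepsilon^{-3}$ known for general nonconvex–concave problems (Thekumparampil et al., 2019). We do not claim that it is optimal.

## 4 Discussion

These results count exact queries. Each iteration also solves an explicit problem with a matrix whose rank grows by at most two per iteration, so we claim no gain in running time when queries are cheap. The constants are not optimized, and we report no experiments.

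The upper bound uses linearity in $y$ and the Euclidean geometry of $x$. We do not determine the complexity of general convex–concave problems on the simplex, and we do not treat noisy oracles. The secants in Step 3 would call for the same-sample evaluations advocated by Mishchenko et al. (2020).

## Appendix A: Proofs

### Proof of Theorem 1

We may increase $L$ so that $L=10^{-4}\delta^{-1/3}$. Fix an iteration and write

$$\rho_1=\|w-z\|,\quad \rho_2=\|w-z^+\|,\quad H^2=\sum_i(\sqrt{y_i}-\sqrt{p_i})^2,\quad \sigma^2=\sum_iy_ic_i'^2 .$$

Each $\phi_i$ is convex and $\theta L$-smooth, is $1$-Lipschitz on $\mathcal X$, and satisfies $\phi_i\le f_i$. Also $\|b_i\|\le1$ and $M\le\sqrt3$. These facts and the choice of parameters give

$$|c_i|,|c_i'|\le2,\qquad \beta_i\le\tfrac14,\qquad \eta\rho_1,\ \eta H\le\tfrac1{16},\qquad \eta\ge\tfrac1{28},\qquad \theta L,\ \eta\theta L\le10^{-4}. \tag{2}$$

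We use the three-point inequality (Chen and Teboulle, 1993). Let $\ell$ be concave, upper semicontinuous and finite at a positive vector, and let $p$ be positive. The maximizer $\hat v$ of $\ell-\mathrm{KL}(\cdot\|p)$ on $\Delta_m$ is then positive, and for all $v$,

$$\ell(v)-\ell(\hat v)\le\mathrm{KL}(v\|p)-\mathrm{KL}(\hat v\|p)-\mathrm{KL}(v\|\hat v).$$

The first lemma treats the dual step.

**Lemma 1.** For every $v\in\operatorname{dom}g$,

$$\eta\big[\langle\phi(w),v-y\rangle-g(v)+g(y)\big]\le\mathrm{KL}(v\|p)-\mathrm{KL}(v\|p^+)+\langle\beta,v\rangle-H^2-\tfrac1{64}\sigma^2 .$$

*Proof.* Let $r=\rho_1c$, so that $\phi(z)+\mathbf B(w-z)=\phi(w)-r$. Apply the three-point inequality to $p^+$ with test point $v$, and to $y$ with test point $p^+$:

$$\langle\eta\phi(w)-\beta,v-p^+\rangle-\eta g(v)+\eta g(p^+)\le\mathrm{KL}(v\|p)-\mathrm{KL}(p^+\|p)-\mathrm{KL}(v\|p^+),$$

$$\eta\langle\phi(w)-r,p^+-y\rangle-\eta g(p^+)+\eta g(y)\le\mathrm{KL}(p^+\|p)-\mathrm{KL}(y\|p)-\mathrm{KL}(p^+\|y).$$

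Add these and put $s=\eta r-\beta$. The left side of the lemma is then at most

$$\mathrm{KL}(v\|p)-\mathrm{KL}(v\|p^+)+\langle\beta,v\rangle-\mathrm{KL}(y\|p)+\big[\langle s,p^+\rangle-\mathrm{KL}(p^+\|y)\big]-\eta\langle r,y\rangle .$$

By the Gibbs variational principle, the bracket is at most $\ln\sum_iy_ie^{s_i}$. By (2), $|s_i|\le1$, so this is at most $\sum_iy_i(s_i+s_i^2)$. Moreover,

$$s_i^2\le2\eta^2r_i^2+2\beta_i^2\le \frac{c_i^2}{128}+\frac{\beta_i}2.$$

Hence the last two terms sum to at most $\sum_iy_i(c_i^2/128-\beta_i/2)\le-\sigma^2/64$. Finally, $\mathrm{KL}(y\|p)\ge H^2$. ∎

The term $-\sigma^2/64$ pays for the error in the primal step.

**Lemma 2.** For every $q\in\mathcal X$,

$$\eta\langle h',w-q\rangle\le\tfrac12\|z-q\|^2-\tfrac12\|z^+-q\|^2-\tfrac13\rho_1^2-\tfrac15\rho_2^2+\tfrac14H^2+\tfrac1{64}\sigma^2 .$$

*Proof.* We have $w=\Pi_{\mathcal X}(z-\eta\tilde h)$, where $\tilde h=h+\mathbf B^\top(y-p)$. The optimality conditions of the two projections give

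$$\eta\langle h',w-q\rangle\le\tfrac12\|z-q\|^2-\tfrac12\|z^+-q\|^2-\tfrac12\rho_1^2-\tfrac12\rho_2^2+\eta\langle h'-\tilde h,w-z^+\rangle. \tag{3}$$

Decompose

$$h'-\tilde h=(J_\phi(w)-J_\phi(z))^\top p+(J_\phi(w)-\mathbf B)^\top(y-p).$$

The first term has norm at most $\theta L\rho_1$. For the second, $(J_\phi(w)-\mathbf B)(w-z^+)=\rho_2c'+\omega$, where

$$\omega_i=\phi_i(z^+)-\phi_i(w)-\langle\nabla\phi_i(w),z^+-w\rangle\in[0,\ \theta L\rho_2^2/2].$$

By (2), the last term of (3) is therefore at most $10^{-4}(\rho_1^2+\rho_2^2)+\eta\rho_2\langle y-p,c'\rangle$.

The identity

$$y_i-p_i=2\sqrt{y_i}(\sqrt{y_i}-\sqrt{p_i})-(\sqrt{y_i}-\sqrt{p_i})^2$$

and the Cauchy–Schwarz inequality give $\langle y-p,c'\rangle\le2H\sigma+2H^2$. Since $\eta H\le1/16$,

$$\eta\rho_2\langle y-p,c'\rangle\le\tfrac18\rho_2(\sigma+H)\le\tfrac{17}{64}\rho_2^2+\tfrac1{64}\sigma^2+\tfrac14H^2 .$$

Substituting into (3) proves the lemma. ∎

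It remains to pay for $\beta_i$. This is done for each row separately.

**Lemma 3.** Let $e_i=\|\nabla f_i(x)-b_i\|^2$ and $e_i^+=\|\nabla f_i(x^+)-b_i^+\|^2$. For every $i$,

$$A^+f_i(x^+)+\tfrac18e_i^+\le Af_i(x)+\tfrac18e_i+\eta\phi_i(w)-\beta_i+10^{-4}(\rho_1^2+\rho_2^2)+\frac{4L}A .$$

*Proof.* Put $\tilde x=x+\theta(w-x)$ and

$$\alpha_1=\|\nabla f_i(x^+)-\nabla f_i(x)\|\le2,\qquad \alpha_2=\|\nabla f_i(\tilde x)-\nabla f_i(x^+)\|.$$

*The slack in Jensen's inequality.* We have $x^+=(1-\lambda)x+\lambda\tilde x$ with $\lambda=\eta/(\theta A^+)$. Here $\lambda\le1/2$, because $\theta A\ge2\bar\eta$. Also,

$$A^+\big[(1-\lambda)f_i(x)+\lambda f_i(\tilde x)\big]=Af_i(x)+\eta\phi_i(w).$$

Convexity and smoothness give, for every $\xi\in\mathbb R^d$,

$$f_i(\xi)\ge f_i(x^+)+\langle\nabla f_i(x^+),\xi-x^+\rangle+\tfrac1{2L}\|\nabla f_i(\xi)-\nabla f_i(x^+)\|^2 .$$

Average this over $\xi=x$ and $\xi=\tilde x$, with weights $1-\lambda$ and $\lambda$. Using (2), we get

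$$Af_i(x)+\eta\phi_i(w)-A^+f_i(x^+)\ \ge\ \frac{A}{4L}\alpha_1^2+\frac{\eta}{2\theta L}\alpha_2^2\ \ge\ \frac A{4L}\alpha_1^2+\alpha_2^2. \tag{4}$$

*The progress of the model.* Let $a=\nabla f_i(x)-b_i$ and $\nu=\alpha_1+\alpha_2+\theta L\max(\rho_1,\rho_2)$. By the mean value theorem, $c_i=\langle\nabla f_i(\xi)-b_i,u\rangle$ for some $\xi$ within distance $\theta\rho_1$ of $\tilde x$. Hence $|c_i-\langle a,u\rangle|\le\nu$, and

$$\|a-c_iu\|^2\le e_i-c_i^2+2|c_i|\nu\le e_i-\tfrac12c_i^2+2\nu^2 .$$

The same bound holds for $c_i'$ and $u'$. The squared norm is convex, and projecting onto the unit ball cannot increase the distance to $\nabla f_i(x)$. Therefore

$$\|\nabla f_i(x)-b_i^+\|^2\le e_i-8\beta_i+2\nu^2 .$$

Replacing $x$ by $x^+$ on the left adds at most $4\alpha_1$, since all the vectors involved lie in the unit ball. Now use

$$\nu^2\le3\alpha_1^2+3\alpha_2^2+3\theta^2L^2(\rho_1^2+\rho_2^2)\qquad\text{and}\qquad\alpha_1^2\le2\alpha_1$$

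to obtain

$$\tfrac18e_i^+\le\tfrac18e_i-\beta_i+2\alpha_1+\alpha_2^2+10^{-4}(\rho_1^2+\rho_2^2). \tag{5}$$

Combine (4) and (5), and note that $2\alpha_1-\frac A{4L}\alpha_1^2\le\frac{4L}A$. ∎

We can now prove the theorem. By concavity of $\mathcal L(q,\cdot)$, the inequality $f\ge\phi$, and convexity of the $\phi_i$,

$$A^+\mathcal L(q,\bar y^+)-A\mathcal L(q,\bar y)\ \ge\ \eta\mathcal L(q,y)\ \ge\ \eta\big[\langle y,\phi(w)\rangle+\langle h',q-w\rangle-g(y)\big].$$

Average Lemma 3 with weights $v_i$, and combine it with this inequality and Lemmas 1 and 2. The terms $\langle\beta,v\rangle$ and $\sigma^2/64$ cancel, leaving

$$\Psi^+-\Psi\le-\big(\tfrac13-10^{-4}\big)\rho_1^2-\big(\tfrac15-10^{-4}\big)\rho_2^2-\tfrac34H^2+\frac{4L}A .$$

Since $M^2=\rho_1^2+H^2$ and $A\ge2/\delta$, the claim follows. ∎

### Proof of Theorem 2

First consider one stage under the hypotheses of Theorem 1. Initially, for all $q$ and $v$,

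$$\Psi\le A\delta+\tfrac12+\ln m+\tfrac18\le3\Omega.$$

Sum Theorem 1 over the first $N$ iterations, drop the nonnegative terms of $\Psi$, and maximize over $q$ and $v$:

$$A\cdot\mathrm{Gap}(x,\bar y)+\tfrac14\sum_{t=1}^NM_t^2\le3\Omega+2\cdot10^{-4}N\delta^{2/3}. \tag{6}$$

The stopping rule allows at most $6\Omega\delta^{-2/3}+1\le7\Omega\delta^{-2/3}$ iterations with $\eta=\bar\eta$. Every other iteration has $M_t^2/4\ge\delta^{2/3}/1024$. The gap is nonnegative, so (6) gives

$$N\le(7+3072)\,\Omega\delta^{-2/3}+0.2048\,N .$$

Thus the stage stops after at most $4000\,\Omega\delta^{-2/3}$ iterations. At that point $A\ge8\Omega/\delta$, and (6) yields $\mathrm{Gap}\le3.8\,\Omega/A\le\delta/2$.

For the general case, take any $x\in\mathcal X$ and let $\bar y$ maximize $\mathcal L(x,\cdot)$. This costs one query, and $\mathrm{Gap}(x,\bar y)\le GD$. For each $k\ge0$ with $\delta_k=2^{-k}GD>\varepsilon$, set

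$$G_k=\max\big\{G,\ 10^3(L^3D^2\delta_k)^{1/4}\big\}.$$

Divide lengths by $D$ and divide $\mathcal L$ by $G_kD$. The rescaled problem has smoothness constant $L'=LD/G_k$ and gap at most $\delta'=\delta_k/(G_kD)\le1$. The choice of $G_k$ ensures $L'\delta'^{1/3}\le10^{-4}$.

One stage therefore reduces the gap to $\delta_{k+1}$, within

$$4000\,\Omega\Big(\frac{G_kD}{\delta_k}\Big)^{2/3}\le4000\,\Omega\left[\Big(\frac{GD}{\delta_k}\Big)^{2/3}+100\sqrt{\frac{LD^2}{\delta_k}}\right]$$

iterations. Summing the geometric series proves the theorem. ∎

### Proof of Corollary 1

*Part 1.* The function $\Phi$ is $\mu$-strongly convex. If $\Phi(x)-\min\Phi\le\delta$, its minimizer lies within $\sqrt{2\delta/\mu}$ of $x$. Apply Theorem 2 with accuracy $\delta/2$ on the intersection of $\mathcal X$ with this ball. The cost is

$$O\big(\log(2m)\big[\sqrt{L/\mu}+(G^2/(\mu\delta))^{1/3}\big]\big).$$

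Start from $\delta=GD$ and sum over the halvings.

*Part 2.* For a level $\tau$, minimize $\max\{f_1-\tau,f_2,\dots,f_m\}$ to accuracy $\varepsilon/2$. Accept $\tau$ if the value found is at most $\varepsilon/2$. Every $\tau\ge f^*$ is accepted, and $|f^*-f_1(x^0)|\le GD$ for any $x^0\in\mathcal X$. Bisection therefore finds an accepted $\tau\le f^*+\varepsilon/2$, and the associated point has the required properties. ∎

### Proof of Theorem 3

All three instances rest on the difficulty of finding the kernel of a Gaussian matrix. Let $\Gamma$ be an $(n-2)\times n$ matrix with independent standard normal entries, and let $a=\mathbf 1/\sqrt n$.

**Lemma 4.** Suppose $\hat x$ is computed from $2T$ adaptively chosen products with $\Gamma$ or $\Gamma^\top$, where $n=150T$. With probability at least $1/2$, all of the following hold:

- (i) $\|\Gamma\|\le3\sqrt n$ and $\max_{i,j}|\Gamma_{ij}|\le3\sqrt{\ln n}$;
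- (ii) some unit vector $x^*\in\ker\Gamma$ satisfies $\langle a,x^*\rangle\ge(6n)^{-1/2}$;
- (iii) $\langle a,\hat x\rangle\le21\|\Gamma\hat x\|$.

*Proof.* Fix the random bits of the method, and count $\Gamma\hat x$ as one more product. There are then $k=2T+1\le3T$ products. Let $K=\ker\Gamma$, and let $P_E$ denote the orthogonal projection onto a subspace $E$.

We give the method extra information, so that after $j$ products it knows subspaces $E_j\subseteq\mathbb R^n$ and $R_j\subseteq\mathbb R^{n-2}$ of codimension $j$. Write $\Gamma_j=P_{R_j}\Gamma P_{E_j}$, regarded as a map from $E_j$ to $R_j$. We maintain three properties:

- (a) $\Gamma-\Gamma_j$ is known, and given all revealed information, $\Gamma_j$ is standard Gaussian;
- (b) $P_{E_j}K\subseteq\ker\Gamma_j$;
- (c) every vector multiplied by $\Gamma$ so far is orthogonal to $E_j$.

They hold for $j=0$. The next product is handled in one of two ways.

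- For a product $\Gamma x$, choose a unit $v\in E_j$ whose span contains $P_{E_j}x$. Reveal $\Gamma_jv$, let $u$ be its normalization, and reveal $\Gamma_j^\top u$.
- For a product $\Gamma^\top y$, choose a unit $u\in R_j$ whose span contains $P_{R_j}y$. Reveal $\Gamma_j^\top u$, let $v$ be its normalization, and reveal $\Gamma_jv$.

In both cases the requested product is now determined. Set $v_{j+1}=v$, $E_{j+1}=E_j\cap v^\perp$ and $R_{j+1}=R_j\cap u^\perp$.

Property (c) is immediate. Property (a) persists because we revealed one row and one column of a Gaussian matrix, each in a direction chosen independently of the remaining block. For (b), take $\xi\in\ker\Gamma_j$. In the first case $P_{R_{j+1}}\Gamma_jv=0$, and in the second case $\langle v,\xi\rangle=0$. Either way, $\Gamma_{j+1}P_{E_{j+1}}\xi=0$.

By (b) and $v\in E_j$, we have $\|P_Kv\|\le\|P_{\ker\Gamma_j}v\|$. In the second case the right side is zero. In the first case, $v$ is chosen before $\Gamma_j$ is examined, and $\ker\Gamma_j$ is a uniformly random plane in $E_j$. The right side then has mean square $2/(n-j)$. Consequently,

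$$\mathbb E\sum_{j=1}^k\|P_Kv_j\|^2\le\frac{2k}{n-k}\le\frac6{147}.$$

By (c), $\hat x$ lies in the span of the orthonormal vectors $v_j$. Markov's inequality shows that, except with probability $1/12$,

$$\|P_K\hat x\|^2\le\tfrac12\|\hat x\|^2. \tag{7}$$

Let $\Gamma^\dagger$ be the pseudoinverse. The mean of the inverse Wishart distribution gives $\mathbb E\|\Gamma^\dagger\|_F^2=n-2$, and rotational invariance gives $\mathbb E\|(\Gamma^\dagger)^\top a\|^2\le1$. The variable $\|P_Ka\|^2$ has the $\mathrm{Beta}(1,\frac{n-2}2)$ law. It has mean $2/n$, and it is below $t$ with probability at most $nt/2$. Hence each of the following four inequalities fails with probability at most $1/12$:

$$\|\Gamma^\dagger\|_F^2\le12n,\qquad\|(\Gamma^\dagger)^\top a\|^2\le12,\qquad\|P_Ka\|^2\le\frac{24}n,\qquad\|P_Ka\|^2\ge\frac1{6n}.$$

We also have $\mathbb P(\|\Gamma\|>3\sqrt n)\le e^{-n/2}$ (Davidson and Szarek, 2001). With a union bound over the entries, (i) fails with probability at most $e^{-n/2}+2n^{-5/2}<1/12$.

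All six events therefore hold with probability at least $1/2$. On their intersection, $x^*=P_Ka/\|P_Ka\|$ gives (ii). By (7),

$$\|P_K\hat x\|\le\|\hat x-P_K\hat x\|=\|\Gamma^\dagger\Gamma\hat x\|\le\sqrt{12n}\,\|\Gamma\hat x\|.$$

Hence

$$\langle a,\hat x\rangle=\langle(\Gamma^\dagger)^\top a,\Gamma\hat x\rangle+\langle P_Ka,P_K\hat x\rangle\le\big(\sqrt{12}+\sqrt{288}\big)\|\Gamma\hat x\|,$$

which proves (iii). ∎

In each instance below, a query can be answered with one product by $\Gamma$ and one by $\Gamma^\top$. We work on the event of Lemma 4. Define the positively homogeneous function

$$\Phi_0(x)=\frac{\|\Gamma x\|_\infty}{\sqrt n}-\frac{\langle a,x\rangle}{21n}.$$

Properties (ii) and (iii), with $\|\Gamma\hat x\|\le\sqrt n\|\Gamma\hat x\|_\infty$, give

$$\Phi_0(\hat x)\ge0,\qquad\Phi_0(x^*)\le-\frac1{52\,n^{3/2}}. \tag{8}$$

*Affine losses.* Take the $2(n-2)$ functions

$$\frac G4\Big(\pm\frac{(\Gamma x)_i}{\sqrt n}-\frac{\langle a,x\rangle}{21n}\Big).$$

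They are $G$-Lipschitz by (i), and their maximum is $G\Phi_0/4$. So (8) gives the first bound in part 1.

*One smooth loss.* Let $\kappa=\min\{G/2,\ L/(155n)\}$ and

$$f_1(x)=\max_{\|s\|\le\kappa}\Big\{\frac{\langle s,\Gamma x\rangle}{3\sqrt n}-\frac{\|s\|^2}{2L}\Big\}-\frac{\kappa\langle a,x\rangle}{63\sqrt n}.$$

By (i), this function is convex, $L$-smooth and $G$-Lipschitz. Property (iii) gives

$$f_1(\hat x)\ge-\frac{\kappa^2}{2L}\ge-\frac{\kappa}{310n},$$

and property (ii) gives $f_1(x^*)\le-\kappa/(155n)$. The error is thus at least $\kappa/(310n)$, which is the second bound in part 1.

*Zero-sum games.* The minimizer plays $(x_+,x_-)\in\Delta_{2n}$, and we put $x=\sqrt n(x_+-x_-)$. The maximizer's action $(i,\pm)$ has payoff

$$\frac1{4\sqrt{\ln n}}\Big(\pm\frac{(\Gamma x)_i}{\sqrt n}-\frac{\langle a,x\rangle}{21n}\Big).$$

By (i), all entries of the payoff matrix lie in $[-1,1]$. The vectors $x$ obtained in this way include the Euclidean unit ball, so (8) gives part 2.

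In each case, with probability at least $1/2$ over $\Gamma$ and the random bits, the instance is admissible and the stated bound holds. By averaging, some fixed admissible instance has the bound with probability at least $1/2$ over the bits. ∎

### Proof of Theorem 4

Put $r=\varepsilon/(2L)$. At the current point $x$, let $\psi=\Phi+L\|\cdot-x\|^2$. This is the primal function of (1) for the losses $f_i+L\|\cdot-x\|^2$. These losses are $L$-strongly convex and $3L$-smooth. On the set $\mathcal X_r=\{w\in\mathcal X:\|w-x\|\le r\}$, they are $(G+\varepsilon)$-Lipschitz.

By Theorem 2, we can minimize $\psi$ over $\mathcal X_r$ to accuracy $Lr^2/4$ with $O(\log(2m)(1+G/\varepsilon)^{2/3})$ queries. Call the result $w$. If $\Phi(w)\le\Phi(x)-Lr^2/4$, move to $w$. Otherwise stop and return $x$.

Suppose $x$ is not $\varepsilon$-stationary. Then the minimizer $x'$ of $\psi$ over $\mathcal X$ is at a distance $R>r$ from $x$, and $\psi(x')\le\psi(x)-LR^2/2$. By convexity, the point of the segment $[x,x']$ at distance $r$ from $x$ has value at most $\psi(x)-Lr^2/2$. Hence

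$$\Phi(w)\le\psi(w)\le\Phi(x)-\frac{Lr^2}4,$$

and the method moves.

The returned point is therefore $\varepsilon$-stationary. The number of moves is at most $4\delta_0/(Lr^2)=16L\delta_0/\varepsilon^2$, which gives the stated bound. ∎
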